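\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{thmB}{THEOREM B}
\newtheorem*{corC}{COROLLARY C}
\newtheorem*{thmD}{THEOREM D}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\upshape (\roman{enumi})}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\EC}{\mathcal E}
\newcommand{\BC}{\mathcal B}
\newcommand{\GC}{\mathcal G}
\newcommand{\HC}{\mathcal H}
\newcommand{\LC}{\mathcal L}
\newcommand{\SC}{\mathcal S}
\newcommand{\TC}{\mathcal T}
\newcommand{\UC}{\mathcal U}
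\newcommand{\CB}{\mathbf C}
\newcommand{\NB}{\mathbf N}
\newcommand{\ZB}{\mathbf Z}
\newcommand{\OB}{\mathbf O}
\newcommand{\eps}{\epsilon}
\newcommand{\sbs}{\subseteq}
\newcommand{\nor}{\trianglelefteq}
\newcommand{\step}[1]{\smallskip\noindent{\sl #1}\par\smallskip}

\begin{document}

\title{The Conductors of the Height Zero Characters are Local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we show that the $p$-part of the conductor of a $p$-height zero character is detected on the direct product of a defect group with a cyclic $p'$-group. This strengthens a theorem of Navarro, Ruhstorfer, Tiep and Vallejo for $p=2$, and proves conjectures of Hung--Schaeffer Fry and of Navarro--Tiep. It also completes the classification of the fields of values of the irreducible characters of degree prime to $p$.
\end{abstract}

\maketitle

\section{Introduction}

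The degree of an irreducible character of a finite group limits the irrationalities among its values. Navarro and Tiep \cite{NT2} classified the fields of values of the characters of odd degree, and Navarro, Ruhstorfer, Tiep and Vallejo extended this to the characters of $2$-height zero. Write $\Q_n=\Q(e^{2\pi i/n})$, and let the conductor $c(\chi)$ be the least $n$ such that $\chi$ has values in $\Q_n$. Their main result \cite[Theorem A]{NRTV} is that
\begin{equation}\label{old}
\Q_{2^a}\sbs \Q_m(\chi)
\end{equation}
whenever $\chi$ has $2$-height zero and $c(\chi)=2^am$ with $m$ odd.

What should \eqref{old} become for an odd prime $p$? If $c(\chi)=p^am$ with $p\nmid m$ and $a\ge1$, the literal analogue $\Q_{p^a}\sbs\Q_{pm}(\chi)$ holds for every character: the extension $\Q_{p^am}/\Q_{pm}$ is cyclic, so its intermediate fields are the $\Q_{p^bm}$. (With \cite[Theorem 5.1]{NRTV}, this observation already settles Conjecture D of that paper.) The real question, open for $p=2$ as well, is where in the group these roots of unity are found. Our main result answers it.

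\begin{thmA}
Let $p$ be a prime, let $G$ be a finite group, and let $\chi\in\Irr(G)$ have height zero in a $p$-block with defect group $D$. Write $c(\chi)=p^am$, where $p\nmid m$. Then there is a $p$-regular $x\in\CB_G(D)$ such that
$$\Q_{p^a}\sbs \Q_{pm}(\chi_{D\times\langle x\rangle}).$$
If $p\nmid\chi(1)$, one can take $x=1$. Moreover, if $a\ge 2$, then $\chi_D$ has a linear constituent of order $p^a$; in particular $p^a\le\exp(D/D')$.
\end{thmA}

For $p=2$, Theorem A is \eqref{old} with $\chi$ replaced by its restriction to a nilpotent subgroup. For every $p$, it shows that $c(\chi_{\NB_G(D)})_p=c(\chi)_p$ when $a\ge2$. This was conjectured by Hung and Schaeffer Fry \cite[Conjecture A]{HS}, who proved it for cyclic defect groups and for characters of prime degree different from $p$. The element $x$ cannot be dropped in general \cite{HS}. We can, however, control what is lost on restriction to a Sylow subgroup.

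\begin{thmB}
Let $\chi\in\Irr(G)$ have $p$-height zero, let $P\in\Syl_p(G)$, and suppose that $c(\chi)_p=p^a>1$. Then
\begin{equation}\label{ineq}
|\Q_{p^a}:\Q_p(\chi_P)|\le\chi(1)_p.
\end{equation}
In particular, $\Q_p(\chi_P)=\Q_{p^a}$ if $p\nmid\chi(1)$.
\end{thmB}

The last assertion is Conjecture C of \cite{NT2}. It was known for quasi-simple groups when $p=2$ \cite{NT2}, for $p$-solvable groups (Isaacs and Navarro; see \cite[\S1]{ZL}), in prime degree \cite{HS}, and for finite reductive groups in defining characteristic \cite{H}. It implies the following classification, which was conjectured for odd $p$ in \cite{NT2}.

\begin{corC}
Let $F$ be an Abelian number field whose conductor has $p$-part $p^a$. Then $F$ is the field of values of an irreducible character of $p'$-degree of some finite group if and only if $p$ does not divide $|\Q_{p^a}:\Q_{p^a}\cap F|$.
\end{corC}

Isaacs and Navarro asked whether \eqref{ineq} holds for all irreducible characters. This would imply \cite[Conjecture B]{HNT}, and Zhou and Liu \cite{ZL} have recently proved it for $p$-solvable groups. Beyond height zero we obtain the following.

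\begin{thmD}
Let $p\ge5$. Suppose that $G$ involves no group $\mathrm{PSL}_{p^2}(q)$ with $p^2\mid q-1$ and no group $\mathrm{PSU}_{p^2}(q)$ with $p^2\mid q+1$. Then \eqref{ineq} holds for every $\chi\in\Irr(G)$ with $c(\chi)_p=p^a>1$.
\end{thmD}

We do not know whether the hypotheses of Theorem D can be removed.

The idea of counting linear constituents modulo $p$ is due to Isaacs and Navarro (see \cite[\S4]{HS}). We refine their count to a ring homomorphism, and show that it can be carried along $p$-permutation bimodules. By a theorem of Rickard, Lusztig induction is given by such a bimodule, so it can be used in the inductive argument just like the Clifford correspondence. What remains is a short list of characters of quasi-simple groups. The proof depends on the Classification of Finite Simple Groups and, for finitely many groups, on character table computations reported in \cite{HS}.

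\section{Conductors and Linear Constituents}

Fix a prime $p$ and a maximal ideal $\pp$ of the ring of algebraic integers containing $p$. Let $\OO$ be a sufficiently large complete discrete valuation ring of characteristic zero whose maximal ideal, also written $\pp$, lies over $\pp$, and whose residue field $\mathbb F$ is algebraically closed. Reduction modulo $\pp$ is denoted by $^*$.

For $e\ge1$, let $\Gamma_e$ be the pro-$p$ group of automorphisms of $\Q^{\rm ab}$ that fix $\Q_{p^e}$ and all $p'$-roots of unity. Thus $\chi$ is $\Gamma_e$-fixed if and only if $c(\chi)_p\le p^e$. Let $\sigma_e\in\Gamma_e$ raise $p$-power roots of unity to the power $1+p^e$. For odd $p$, it generates $\Gamma_e$ topologically.

Let $D$ be a $p$-group and $\Lin(D)$ its group of linear characters. For an $\OO$-combination $\Psi$ of characters of $D$, set
$$\mu(\Psi)=\sum_{\lambda\in\Lin(D)}[\Psi,\lambda]^*\,\lambda^p\in\mathbb F[\Lin(D)].$$
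We say that $\omega\in\Lin(D)$ \emph{occurs} in $\mu(\Psi)$ if its coefficient is non-zero.

\begin{lem}\label{mu}
\begin{enumerate}
\item $\mu$ vanishes on characters induced from proper subgroups.
\item $\mu$ is a ring homomorphism that commutes with inflation, and the coefficients of $\mu(\Psi)$ add up to $\Psi(1)^*$.
\item If $\Psi$ is a $\Gamma_e$-fixed character, then every $\omega$ occurring in $\mu(\Psi)$ has order dividing $p^{e-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\Psi$ is induced from a maximal subgroup $S$, then both $[\Psi,\lambda]$ and $\lambda^p$ are constant on the cosets of $\Lin(D/S)$, which have size $p$. This gives (i). The characters induced from proper subgroups span an ideal which contains all non-linear irreducible characters, and (ii) follows. If $\lambda$ has order $p^b>p^e$, then $\sigma_{b-1}\in\Gamma_e$ permutes the characters $\lambda'$ with $\lambda'^p=\lambda^p$ in orbits of length $p$. This gives (iii).
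\end{proof}

If $\chi$ is a character of $G$, $D\le G$ is a $p$-subgroup and $x\in\CB_G(D)$ is $p$-regular, we define
$$\chi_x(u)=\chi(ux)\qquad(u\in D).$$
Then $\chi_x=\sum_\zeta\zeta\Psi_\zeta$, where $\Psi_\zeta$ is the character of $D$ on the $\zeta$-eigenspace of $x$. If $\chi$ is $\Gamma_e$-fixed, so is each $\Psi_\zeta$. Hence Lemma \ref{mu}(iii) applies to $\chi_x$.

For a $p$-group $R$, write $R^{p^k}=\langle u^{p^k}:u\in R\rangle$. The next two lemmas are taken, in essence, from \cite[\S\S2--3]{ZL}.

\begin{lem}\label{power}
Let $S\le R$ have index $p^i$, let $J\nor R$ with $J\le R^{p^k}$, and let $\Psi$ be an $\OO$-combination of characters of $S$. If $i\ge k$, then $[(\Psi^R)_J,1]\in p^k\OO$. If $i<k$, then $J\le S^{p^{k-i}}$ and $[(\Psi^R)_J,1]=p^i[\Psi_J,1]$.
\end{lem}

\begin{proof}
By Mackey's formula, $[(\Psi^R)_J,1]=|R:SJ|\,[\Psi_{S\cap J},1]$. A subgroup of index $p^j$ contains all $p^j$-th powers, and if $i\ge k$ then $S$ lies in a subgroup of index $p^k$. Both claims follow.
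\end{proof}

\begin{lem}\label{count}
Let $\chi\in\Irr(G)$, $P\in\Syl_p(G)$, $c(\chi)_p=p^a>1$ and $\chi(1)_p=p^h$. Then \eqref{ineq} holds if $a\le h+1$, or if $p^{h+1}$ divides $[\chi_J,1]$ for $J=P^{p^{a-1}}$.
\end{lem}

\begin{proof}
We have $\Q_p\sbs\Q_p(\chi_P)\sbs\Q_{p^a}$, which gives the first case. In the second, the constituents of $\chi_P$ that are non-trivial on $J$ have total degree not divisible by $p^{h+1}$. They are permuted by the $p$-group $H=\Gal(\Q_{|P|}/\Q_p(\chi_P))$, so some orbit sum $\Xi$ has degree at most $p^h$. Some $u\in P$ has an eigenvalue of order at least $p^a$ in $\Xi$. Its $H$-conjugates are also eigenvalues of $u$, and there are at least $|\Q_{p^a}:\Q_p(\chi_P)|$ of them.
\end{proof}

\section{Bimodules and Height Zero Characters}

We use \cite{N1} for the basic theory of blocks. For $\chi\in\Irr(G)$, define $d(\chi)$ by $p^{d(\chi)}=|G|_p/\chi(1)_p$. Recall that if $\chi$ has height zero, then so do the irreducible constituents of its restrictions to normal subgroups (Murai; see \cite[Theorem 3.1]{NRTV}).

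\begin{lem}\label{crit}
A character $\chi\in\Irr(G)$ has height zero if and only if there are a $p$-subgroup $D$ with $|D|\ge p^{d(\chi)}$ and a $p$-regular $x\in\CB_G(D)$ with $\chi(x)\notin\pp$. In that case every defect group can serve as $D$.
\end{lem}

\begin{proof}
If $\chi$ has height zero, take $x$ in a defect class of its block. Conversely, the algebraic integer $|x^G|\chi(x)/\chi(1)$ has valuation at most zero. So it is not in $\pp$, and $|\CB_G(x)|_p=p^{d(\chi)}$. By the Min--Max theorem, the defect groups have order at most $p^{d(\chi)}$.
\end{proof}

Let $G$ and $K$ be finite groups. A \emph{diagonal bimodule} is a formal $\Z$-combination $X$ of indecomposable $p$-permutation $\OO[G\times K]$-modules whose vertices meet $G\times1$ and $1\times K$ trivially. Tensoring over $K$ takes a character $\xi$ of $K$ to a generalized character $X\otimes\xi$ of $G$.

\begin{lem}\label{bimod}
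Let $X$ be a diagonal bimodule, $R\le G$ a $p$-subgroup, and $x\in\CB_G(R)$ a $p$-regular element. For every character $\xi$ of $K$, we can write
$$(X\otimes\xi)_x=\sum_i c_i\,(\xi_{y_i}\circ\varphi_i)^R$$
on $R$. Here $c_i\in\OO$, $S_i\le R$, the maps $\varphi_i\colon S_i\to K$ are injective homomorphisms whose graphs lie in vertices of terms of $X$, and the $y_i\in\CB_K(\varphi_i(S_i))$ are $p$-regular.
\end{lem}

\begin{proof}
Restrict $X$ to $R\times\langle x\rangle\times K$ and split it into eigenspaces of $x$. We may then assume that $G=R$, that $x=1$, and that $X$ is indecomposable, with vertex the graph of an injection $\varphi\colon S\to K$. We use induction on $|S|$. Regard $\OO K$ as an $(\OO S,\OO K)$-bimodule through $\varphi$. Then $X$ is a summand of $\OO R\otimes_{\OO S}\OO K$. By Green's indecomposability theorem, $X\cong\OO R\otimes_{\OO S}f\OO K$ for an idempotent $f\in(\OO K)^{\varphi(S)}$.

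Let $C=\CB_K(\varphi(S))$, and choose an idempotent $j\in\OO C$ with the same image as $f$ under the Brauer homomorphism of $\varphi(S)$. Then $f\OO K$ and $j\OO K$ differ only by summands with smaller vertices, so by induction we may replace $f$ by $j$. Now $j\OO K\otimes\xi$ is the character $u\mapsto\xi(\varphi(u)j)$ of $S$. Since projective characters vanish on $p$-singular elements, $j$ is congruent modulo $[\OO C,\OO C]$ to an $\OO$-combination of $p$-regular elements of $C$. The result follows.
\end{proof}

We say that $\chi\in\Irr(G)$ \emph{descends} to $\xi\in\Irr(K)$ if $\ZB(G)\le K<G$, $d(\xi)=d(\chi)$, and $\chi=\pm X\otimes\xi$ for a diagonal bimodule $X$ with rational character. In that case $\Q(\chi)\sbs\Q(\xi)$. For instance, if $\chi=\xi^G$ with $K<G$, then $\chi$ descends to $\xi$, with $X=\OO G$.

An \emph{$e$-witness} for $\chi\in\Irr(G)$ is a pair $(D,x)$, where $D$ is a $p$-subgroup with $|D|\ge p^{d(\chi)}$ and $x\in\CB_G(D)$ is $p$-regular, such that a character of order dividing $p^{e-1}$ occurs in $\mu(\chi_x)$.

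\begin{lem}\label{wit}
Suppose that $\chi\in\Irr(G)$ has height zero and has an $e$-witness $(D,x)$. Then $D$ is a defect group of the block of $\chi$. Moreover, each of the following characters has height zero and has an $e$-witness:
\begin{enumerate}
\item $\chi$, viewed as a character of $G/Z$, where $Z\le\ker\chi$ is normal;
\item the inflation of $\chi$ to a finite central extension of $G$;
\item any character to which $\chi$ descends.
\end{enumerate}
\end{lem}

\begin{proof}
If $\chi=\pm X\otimes\xi$, then Lemmas \ref{mu}(i) and \ref{bimod} give
\begin{equation}\label{top}
\mu(\chi_x)=\pm\sum_{S_i=D}c_i^*\,\mu(\xi_{y_i}\circ\varphi_i).
\end{equation}
Take $\xi=\chi$ and let $X$ be the block algebra, whose vertices are diagonal copies of the defect groups. The sum is non-empty, so $D$ lies in a defect group, and equals it by order.

By Lemma \ref{crit}, choose a $p$-regular $x_0\in\CB_G(D)$ with $\chi(x_0)\notin\pp$. For (i), use the images of $D$, $x$ and $x_0$, noting that $|DZ/Z|\ge|D|/|Z|_p$. For (ii), use the Sylow $p$-subgroup of the preimage of $D$ and $p$-regular preimages of $x$ and $x_0$. For (iii), equation \eqref{top} shows that some $(\varphi_i(D),y_i)$ is an $e$-witness for $\xi$. Adding the coefficients in the same equation for $x_0$ gives $\xi(y)\notin\pp$ for one of the elements $y$ appearing there. So $\xi$ has height zero by Lemma \ref{crit}.
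\end{proof}

\section{Character Triples and Lusztig Induction}

Our inductions are on $|G:\ZB(\chi)|$, where $\ZB(\chi)$ is the subgroup of elements that act as scalars. This section provides two ways to make this index smaller. The first is a standard use of character triples.

\begin{lem}\label{fact}
Let $\chi\in\Irr(G)$ and $N\nor G$ with $N\not\le\ZB(\chi)$. Suppose that $\chi_N$ is a multiple of a $\Gamma_e$-fixed $\theta\in\Irr(N)$, and that $p$ is odd or $\theta$ has height zero. Then there is a finite central extension $\hat G$ of $G$, containing $N$ as a normal subgroup, on which $\chi=\tau\beta$, where $\tau$ is a $\Gamma_e$-fixed extension of $\theta$, $\beta\in\Irr(\hat G/N)$, and $|\hat G/N:\ZB(\beta)|<|G:\ZB(\chi)|$.
\end{lem}

\begin{proof}
Choose $\hat G$ so that $\theta$ extends to some $\tau$ (see \cite[Chapter 5]{N2}). By Gallagher's theorem, $\chi=\tau\beta$, and $\tau^\sigma=\eps_\sigma\tau$ for a unique $\eps_\sigma\in\Lin(\hat G/N)$, for each $\sigma\in\Gamma_e$. The $p'$-part of $\eps_\sigma$ defines a homomorphism on $\Gamma_e$, so it is trivial. Replace $\hat G$ by
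$$\{(g,z)\in\hat G\times\mathbb C^\times:\eps_{\sigma_e}(g)=z^{p^e}\}.$$
Then $\eps_{\sigma_e}=\alpha^{p^e}$, where $\alpha(g,z)=z$. After replacing $\tau$ by $\alpha^{-1}\tau$, we have $\eps_{\sigma_e}=1$. If $p$ is odd, $\tau$ is now $\Gamma_e$-fixed.

Suppose that $\theta$ has height zero, and let $D$ be a defect group for $\tau$. Since $D\cap N$ is a defect group for $\theta$, we have $|D|\le p^{d(\tau)}$, so $\tau$ has height zero. By Lemma \ref{crit}, some $p$-regular element of $\CB_{\hat G}(D)$ has an eigenspace of $p'$-dimension. The character $\Psi$ of $D$ on it satisfies $\Psi^\sigma=\eps_\sigma\Psi$. Taking determinants gives $(\eps_\sigma)_D=\rho^\sigma/\rho$, where $\rho\in\Lin(D)$ is defined by $\rho^{\Psi(1)}=\det\Psi$. The choice $\sigma=\sigma_e$ shows that $\rho^{p^e}=1$, so every $\eps_\sigma$ is trivial on $D$. As $\tau$ vanishes on the elements whose $p$-part is not conjugate into $D$, we get $\tau^\sigma=\tau$.

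Finally, $N$ and the preimage of $\ZB(\chi)$ act as scalars in $\beta$.
\end{proof}

For the second method we use Deligne--Lusztig theory, as in \cite{GM}. Let $\GC$ be a connected reductive group in characteristic $r\neq p$, with a Steinberg map $F$ and dual group $\GC^*$. By a \emph{pair} $(\TC,s)$ we mean an $F$-stable maximal torus $\TC$ and an element $s$ of $(X(\TC)\otimes\Q/\Z)^F\cong\Irr(\TC^F)$. We also regard $s$ as a semisimple element of $\GC^{*F}$. Let $W^\circ(s)$ be the group generated by the reflections whose coroots vanish on $s$. Two pairs define the same rational series $\EC(\GC^F,s)$ if and only if the second is $y(\TC,s)$ for some $y\in\GC$ with $y^{-1}F(y)\TC\in W^\circ(s)$; see \cite[\S9]{BR}.

Let $\LC\UC$ be a parabolic subgroup with $F$-stable Levi factor $\LC$, and let $Y=\{y\UC:y^{-1}F(y)\in\UC F(\UC)\}$. Suppose that
\begin{equation}\label{levi}
\CB^\circ_{\GC^*}(s)\,\CB_{\GC^*}(s)^F\le\LC^*.
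\end{equation}
Then $\pm R_\LC^\GC$ is a bijection $\EC(\LC^F,s)\to\EC(\GC^F,s)$, and the part of $H_c^*(Y,\overline\Q_\ell)$ belonging to $\EC(\LC^F,s)$ lies in a single degree. This is \cite[Theorem 11.7]{BR} and \cite[Theorem 7.7]{BDR}, for a prime $\ell$ not dividing $|\GC^F|$.

Now let $\GC$ be simple and simply connected. Let $B(s)$ be the group of all automorphisms of the root system that fix $s$ and commute with $F$ modulo $W^\circ(s)$. We call $(\TC,s)$ \emph{rigid} if $B(s)$ fixes no non-zero vector of $X(\TC)\otimes\mathbb R$. A quasi-simple group is \emph{generic} if its universal cover is such a group $\GC^F$, with $r\ne p$. An irreducible character of a generic group is \emph{rigid} if its series is defined by some rigid pair.

\begin{thm}\label{lus}
Let $N\nor G$ be the product of the $G$-conjugates of a generic component $N_1$. Let $\chi\in\Irr(G)$ lie over a $G$-invariant $\theta\in\Irr(N)$, and let $\theta_1\in\Irr(N_1)$ lie under $\theta$. If $\theta_1$ is not rigid, then $\chi$ descends to a character of a proper subgroup.
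\end{thm}

\begin{proof}
\step{Step 1. The action of $G$ on $N$ can be made algebraic.}
We use restriction of scalars, an idea of Digne that was exploited in block theory by Ruhstorfer \cite{Ru}. Let $\GC_1^{F_1}$ be the universal cover of $N_1$. Write $F_1=F_0^m\gamma$, where $F_0$ is the standard Frobenius map over the prime field (or the special isogeny, when there is one) and $\gamma$ is a graph automorphism commuting with $F_0$. On $\GC_1^m$, let
$$\iota(g_1,\dots,g_m)=(\gamma g_m,g_1,\dots,g_{m-1}),\qquad F=F_0\iota.$$
The first projection identifies the $F$-fixed points with $\GC_1^{F_1}$, and $\iota$ acts on them as $F_0^{-1}$. Consider the group generated by $\iota$, the $F$-fixed points of the adjoint group, and the graph automorphisms commuting with $\gamma$. It consists of algebraic automorphisms commuting with $F$, and by \cite[Theorem 2.5.1]{GLS} it restricts isomorphically onto $\Aut(\GC_1^{F_1})$.

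Let $\GC$ be the direct product of copies of $\GC_1^m$, one for each conjugate of $N_1$. Then $N=\GC^F/Z$ with $Z$ central. The group $G$ acts on $\GC$ by algebraic automorphisms commuting with $F$, and $N$ acts by conjugation. Form $\HC=\GC\rtimes G$, with $F$ acting trivially on $G$.

\step{Step 2. The choice of the subgroup.}
Let $(\TC,s)$ be a pair for $\theta$. Let $\BC$ be the group of those $h\in\HC$ that stabilize $(\TC,s)$ and satisfy $F(h)h^{-1}\TC\in W^\circ(s)$. It is $F$-stable. Each $g\in G$ fixes $\theta$, so $g(\TC,s)=y(\TC,s)$ for some $y\in\GC$ with $y^{-1}F(y)\TC\in W^\circ(s)$. Then $y^{-1}g\in\BC$, and hence $\HC=\GC\BC$.

The first component $(\TC_1,s_1)$ of $(\TC,s)$ is a pair for $\theta_1$, and $F^m$ acts on the first simple factor as $F_1$. So the stabilizer of this factor in $\BC$ acts on $X(\TC_1)$ through a subgroup of $B(s_1)$. It therefore fixes a non-zero cocharacter of $\TC_1$. Summing over an orbit, we find that $\BC$ fixes a non-zero cocharacter of $\TC$.

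Let $\SC\ne1$ be the $F$-stable torus generated by the $\BC$-fixed cocharacters. Set
$$\LC=\CB_\GC(\SC),\qquad K=\CB_G(\SC),\qquad L=K\cap N=\LC^F/Z.$$
Then $\LC$ is a proper Levi subgroup, so $\ZB(G)\le K<G$. We have $\CB_\HC(\SC)=\LC\BC$, and Lang's theorem in $\LC$ gives $G=NK$. A cocharacter of $\SC$ in general position defines a $K$-stable parabolic subgroup $\LC\UC$. Condition \eqref{levi} holds, because $\BC$ contains representatives of all elements of the Weyl group that fix $s$ and commute with $F$ modulo $W^\circ(s)$.

Let $\psi\in\EC(\LC^F,s)$ satisfy $R_\LC^\GC\psi=\pm\theta$. It is trivial on $Z$. If $k=lh\in K$ with $l\in\LC$ and $h\in\BC$, then $k(\TC,s)=l(\TC,s)$ and $l^{-1}F(l)=hF(h)^{-1}$. So $K$ stabilizes $\EC(\LC^F,s)$, and therefore fixes $\psi$.

\step{Step 3. The bimodule.}
The group $\Delta=\{(nk,k):n\in N,\ k\in K\}\le G\times K$ acts on $Y/Z$ by $(nk,k)\cdot y\UC=n\,k(y)\UC$. The subgroup $\Delta\cap(1\times K)=1\times L$ acts freely, and the point stabilizers in $\Delta\cap(G\times1)=N\times1$ are $r$-groups. By Rickard's theorem \cite{Ri}, $R\Gamma_c(Y/Z,\OO)$ is represented by a bounded complex whose terms are summands of sums of permutation modules on $\Delta$-orbits of points. Let $X$ be the alternating sum of these terms, induced to $G\times K$. Then $X$ is a diagonal bimodule. Its character is rational, since Lefschetz numbers are integers independent of $\ell$.

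Let $E$ be the part of $H_c^*(Y/Z,\overline\Q_\ell)$ on which $L$ acts as a multiple of $\bar\psi$. It is a $\Delta$-module lying in a single degree, and it affords $\theta\times\bar\psi$ on $N\times L$. Let $V$ afford $\chi$. Then $U=\operatorname{Hom}_N(E,V)$ is a module for $\Delta/(N\times1)\cong K$, whose character $\xi$ satisfies $\xi_L=(\chi(1)/\theta(1))\psi$. Evaluation is a non-zero $G$-homomorphism from the $L$-coinvariants of $E\otimes U$ to $V$, and it is an isomorphism by dimension. Thus $\chi=\pm X\otimes\xi$. A proper submodule of $U$ would give one of $V$, so $\xi$ is irreducible. Finally, $\chi(1)/\xi(1)=\theta(1)/\psi(1)=|G:K|_{r'}$, and so $d(\xi)=d(\chi)$.
\end{proof}

\section{The Reduction}

The following statement on quasi-simple groups is proved in the next section.

\begin{thm}\label{qs}
Let $N$ be quasi-simple, and let $\theta\in\Irr(N)$ have height zero in a block with defect group $Q$. Suppose that $\theta_Q$ has a linear constituent of order dividing $p^e$. Then either $\theta$ is $\Gamma_e$-fixed, or $N$ is generic and $\theta$ is not rigid.
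\end{thm}

Granting it, we prove the result from which Theorems A and B follow.

\begin{thm}\label{main}
If $\chi\in\Irr(G)$ has height zero and has an $e$-witness, then $\chi$ is $\Gamma_e$-fixed.
\end{thm}

\begin{proof}
Take a counterexample with $|G:\ZB(\chi)|$ minimal, and an $e$-witness $(D,x)$. By Lemma \ref{wit}, we may assume that $\chi$ is faithful, and $\chi$ does not descend. In particular, $\chi$ is primitive. If $\chi$ is linear, then $D\in\Syl_p(G)$ and $(\chi_D)^{p^e}=1$, so $\chi$ is $\Gamma_e$-fixed. Hence $G$ is not abelian.

\step{Step 1. If $N\nor G$ is not central, then the irreducible constituent $\theta$ of $\chi_N$ is not $\Gamma_e$-fixed.}
Otherwise write $\chi=\tau\beta$ as in Lemma \ref{fact}. By Lemma \ref{wit}(ii), we may take $(D,x)$ in $\hat G$. Since $D\cap N$ is a defect group for the height zero character $\theta$, we have
$$|DN/N|=p^{d(\chi)-d(\theta)}=p^{d(\beta)}.$$
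If $x_0\in\CB_{\hat G}(D)$ is $p$-regular with $\chi(x_0)\notin\pp$, then $\beta(x_0)\notin\pp$. So $\beta$ has height zero by Lemma \ref{crit}. Now $\mu(\chi_x)=\mu(\tau_x)\mu(\beta_x)$, and only characters of order dividing $p^{e-1}$ occur in $\mu(\tau_x)$. Hence such a character occurs in $\mu(\beta_x)$, and $(DN/N,xN)$ is an $e$-witness for $\beta$. By minimality $\beta$ is $\Gamma_e$-fixed, and then so is $\chi$.

\step{Step 2. The final contradiction.}
By Step 1, $\OB_{p'}(G)$ is central. The constituent of $\chi$ on $\OB_p(G)$ has height zero, so it is linear, and $\OB_p(G)$ is central too. Thus $G$ has a component $N_1$. Let $N$ be the product of its conjugates, and let $\theta\in\Irr(N)$ and $\theta_1\in\Irr(N_1)$ lie under $\chi$. As $\theta$ is a product of conjugates of $\theta_1$, Step 1 shows that $\theta_1$ is not $\Gamma_e$-fixed.

The character $\theta_1$ has height zero, and $Q=D\cap N_1$ is a defect group for it, by two applications of \cite[Theorem 9.26]{N1}. The witness provides a linear constituent of $\chi_D$ of order dividing $p^e$, and its restriction to $Q$ lies under $\theta_1$. By Theorems \ref{qs} and \ref{lus}, $\chi$ descends, which is a contradiction.
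\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $a\ge2$. Choose a $p$-regular $x\in\CB_G(D)$ with $\chi(x)\notin\pp$, taking $x=1$ if $p\nmid\chi(1)$. Apply Theorem \ref{main} with $e=a-1$ and Lemma \ref{mu}(iii) with $e=a$. They show that every character occurring in $\mu(\chi_x)$ has order $p^{a-1}$. Therefore
$$\sum_{\lambda\in\Lin(D),\ o(\lambda)=p^a}[\chi_x,\lambda]\equiv\chi(x)\not\equiv0\pmod\pp.$$
In particular, one of these $\lambda$ is a constituent of $\chi_D$. An automorphism $\sigma$ of $\Q_{p^am}$ over $\Q_{pm}(\chi_{D\times\langle x\rangle})$ extends to an element of $\Gamma_1$. It permutes the characters $\lambda$ in the sum and preserves the numbers $[\chi_x,\lambda]$, which are sums of $p'$-roots of unity. Its orbits have $p$-power length, so it fixes some $\lambda$. Hence $\sigma$ fixes $\Q_{p^a}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Write $\chi(1)_p=p^h$, $e=a-1$ and $J=P^{p^e}$. By Lemma \ref{count}, we may assume that $e\ge h+1$, and we must show that $[\chi_J,1]\in p^h\pp$. Applying Lemma \ref{bimod} to the block algebra gives
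$$\chi_P=\sum_ic_i\,(\Psi_i)^P,\qquad \Psi_i=\chi_{y_i}\circ\varphi_i,$$
with $|P:S_i|\ge p^h$. By Lemma \ref{power}, the terms with $|P:S_i|>p^h$ contribute multiples of $p^{h+1}$.

If $|P:S_i|=p^h$, then $(S_i)^{p^e}\le J\le(S_i)^p$, and the contribution is $c_ip^h[(\Psi_i)_J,1]$. Modulo $p$, the last factor is the sum of the $[\Psi_i,\lambda]$ over $\lambda\in\Lin(S_i/J)$. These $\lambda$ have order dividing $p^e$, and they form a union of fibres of the map $\lambda\mapsto\lambda^p$ on $\Lin(S_i)$. By Theorem \ref{main}, $(\varphi_i(S_i),y_i)$ is not an $e$-witness. So the sum over each fibre lies in $\pp$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Suppose that $F=\Q(\chi)$ with $p\nmid\chi(1)$ and $a\ge1$. Then $\Q(\chi_P)\sbs\Q_{p^a}\cap F$, and $|\Q_{p^a}:\Q(\chi_P)|$ divides $p-1$ by Theorem B. The converse is \cite[Theorem B2]{NT2}.
\end{proof}

\section{Quasi-simple Groups}

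We now prove Theorem \ref{qs}, keeping its notation. Let $S=N/\ZB(N)$. The first lemma deals with the centre.

\begin{lem}\label{centre}
Let $Z=\OB_p(\ZB(N))$. If all height zero characters in the block of $\theta$ that are trivial on $Z$ are $\Gamma_e$-fixed, then so is $\theta$.
\end{lem}

\begin{proof}
Let $\lambda$ be the given linear constituent of $\theta_Q$. Let $\Omega$ be a characteristic biset for the fusion system of the block \cite[Proposition 5.5]{BLO}. Transfer along $\Omega$ takes $\lambda$ to a fusion-stable linear character of order dividing $p^e$. Since the morphisms of the fusion system fix the elements of $Z$, this character agrees with $\lambda^{|\Omega|/|Q|}$ on $Z$. The exponent is prime to $p$, so some power $\eta$ of this character agrees with $\lambda$ on $Z$.

The Brou\'e--Puig construction \cite{BP} gives a generalized character $\theta_0=\eta^{-1}*\theta$ in the same block. It has norm $1$ and degree $\theta(1)$, so it is irreducible of height zero. It is trivial on $Z$, hence $\Gamma_e$-fixed. The values of $\theta=\eta*\theta_0$ are formed from those of $\eta$ and $\theta_0$ and from coefficients of block idempotents, all of which are $\Gamma_e$-fixed.
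\end{proof}

We also need the following known fact.
\begin{equation}\label{odd}
\parbox{0.85\textwidth}{If $S$ is of Lie type, and is neither the Tits group nor of type $A$ or $E_6$ (twisted or not) in odd characteristic, then the irreducible characters of $N$ of odd degree are $2$-rational.}
\end{equation}
Indeed, these characters are trivial on $\OB_2(\ZB(N))$, and $P/P'$ is elementary abelian for $P\in\Syl_2(S)$ \cite{NT1}. So they are fixed by $\sigma_1$ \cite[Theorem 1]{Ma}, and then $2$-rational by \cite[Theorem A1]{NT2}.

\begin{thm}\label{nongen}
Theorem \ref{qs} holds if $N$ is not generic.
\end{thm}

\begin{proof}
(a) Suppose that $S$ is alternating of degree at least $8$, or that the universal cover of $S$ is $\GC^F$ in characteristic $p$. For odd $p$, every irreducible character of $N$ is $\Gamma_1$-fixed \cite[Theorem 6.1]{NT2}. Let $p=2$. The characters of alternating groups are $2$-rational (see the proof of \cite[Theorem 7.4]{NRTV}), and Lemma \ref{centre} applies. In defining characteristic, $\theta$ has defect zero or odd degree \cite{Hum}, and \eqref{odd} applies.

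(b) In the remaining cases, $S$ is sporadic, alternating of degree at most $7$, the Tits group, or has an exceptional multiplier. The computations reported in the proof of \cite[Theorem 5.2]{HS} show that all height zero characters of $N/\OB_p(\ZB(N))$ are $\Gamma_1$-fixed, unless $p=2$ and $N={}^2F_4(2)'$. So Lemma \ref{centre} leaves only this case.

(c) Here $\theta$ has defect zero or odd degree, and we may assume the latter. By \cite{Atlas}, $N$ has eight irreducible characters of odd degree. They all extend to $H={}^2F_4(2)$ and have values in $\Q(i)$, and some are not rational. So we may assume that $e=1$. As $Q$ is self-normalizing, $|Q:Q'|=8$ by \cite{MS}. Also, $Q/Q'$ is not elementary abelian, by \cite[Theorem 1]{Ma}. Thus $Q$ has at most four linear characters of order dividing $2$.

Let $U\ge Q$ be a Sylow $2$-subgroup, that is, a Borel subgroup, of $H$. It has four linear characters $\nu$ with $\nu^2=1$ that are trivial on the non-simple root subgroups. Conjugates of these subgroups generate $H$, so the non-trivial character of $U/Q$ is not one of the four. Hence their restrictions to $Q$ are distinct, and $\theta$ lies under a constituent of some $\nu^H$. It suffices to show that all these constituents are $2$-rational.

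If $\nu=1$, they form the principal series. Their degrees $1$, $78$, $351$, $650$, $675$, $1248$ and $4096$ are distinct, so they are rational. If $\nu$ is non-trivial on both simple root subgroups, then $\nu^H$ is the Gelfand--Graev character. It has one constituent in each Lusztig series, and these series are $\Gamma_1$-stable. Otherwise $\nu^H=R_L^H(\mathrm{St})+R_L^H(\nu')$, where $L$ is a Levi subgroup $\mathsf S_3$ or ${}^2B_2(2)$ and $\nu'$ is its cuspidal linear character of order $2$. The first summand lies in the principal series. The second is rational, of norm $2$ and odd degree, so its two constituents are rational.
\end{proof}

From now on $N$ is generic. Inflating $\theta$, we may assume that $N=\GC^F$ and $\theta\in\EC(N,s)$, where $(\TC,s)$ is rigid. We shall prove that $\theta$ is $\Gamma_1$-fixed, except in one family of blocks where Lemma \ref{centre} is used. Write $s=ts'$, where $t$ is the $p$-part of $s$, and $A(s)=\CB_{\GC^*}(s)/\CB^\circ_{\GC^*}(s)$. The next two lemmas do not use the height of $\theta$. The first is a variation on Bonnaf\'e's classification of quasi-isolated elements \cite{Bo}.

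\begin{lem}\label{rigid}
If $\GC$ is not of type $A$, then $o(s)\le6$. If $N=\mathrm{SL}_n(\eps q)$, then a preimage of $s$ in $\mathrm{GL}_n$ has eigenvalues $c\zeta^i$, $0\le i<o(s)$, where $\zeta$ has order $o(s)$, and the multiplicities are constant or alternate between two values. In this case $o(s)$ divides $2\gcd(n,q-\eps)$.
\end{lem}

\begin{proof}
After conjugation, lift $s$ to a point $v$ in the closed fundamental alcove of $\GC^*$. Then $B(s)$ acts as the affine group $W_v\rtimes A$ fixing $v$, where $W_v$ is generated by the reflections through $v$ and $A$ stabilizes the alcove. This group fixes the barycentre of each $A$-orbit on the vertices of the smallest face containing $v$. By rigidity there is just one orbit $\Omega$, and $v$ is its barycentre. If $b$ is the common mark of the vertices in $\Omega$, then $o(s)$ divides $b|\Omega|$. The extended Dynkin diagrams show that $b|\Omega|\le6$ outside type $A$.

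In type $A$, the group $A$ acts on an $n$-cycle by rotations and reflections. We have $o(s)=|\Omega|$, and the multiplicities are the gaps between consecutive elements of $\Omega$. The rotations in $A$ form a subgroup of order $|\Omega|$ or $|\Omega|/2$. It embeds in $A(s)^F$, whose order divides $\gcd(n,q-\eps)$.
\end{proof}

\begin{lem}\label{small}
Suppose that $t^p=1$. Then $\theta$ is $\Gamma_1$-fixed in each of these cases:
\begin{enumerate}
\item $p$ is odd, or $\GC$ has type $A$;
\item $p=2$, $F$ is a Frobenius map, $\CB^\circ_{\GC^*}(s)$ has no component of type $F_4$, $E_7$ or $E_8$, and $o(s)$ or $|\ZB(\GC)|$ is odd.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that we are in case (i) and that $\GC$ is not of type $E_7$ or $E_8$. We show, by induction on the dimension of an $F$-stable Levi subgroup $\LC$ of $\GC$, that $\psi\in\EC(\LC^F,s_0)$ is $\Gamma_1$-fixed whenever $o(s_0)_p\le p$. Let $y\in\LC^F$, and let $C$ be the connected centralizer in $\LC$ of its semisimple part.

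If $C$ lies in a proper Levi subgroup, it lies in an $F$-stable one $\mathcal M$. Then $\psi(y)={}^*R^\LC_{\mathcal M}\psi(y)$ by the character formula. The constituents of ${}^*R^\LC_{\mathcal M}\psi$ lie in series labelled by conjugates of $s_0$, and induction applies.

Otherwise the $p$-part $u$ of $y$ is isolated in $\LC$. If $p$ is good for $\LC$, then $u$ is central. The central character of $\psi$ has order dividing $o(s_0)$, so $\psi(y)$ is a $p$-th root of unity times the value of $\psi$ at a $p$-regular element. If $p$ is bad for $\LC$, then $p=3$ and $\LC=\GC$ has type $G_2$, $F_4$ or $E_6$, where isolated $3$-elements satisfy $u^3=1$. In both cases $\psi(y)$ is $\Gamma_1$-fixed.

(b) In the other cases, take a regular embedding $\GC\le\tilde\GC$. Either $t=1$ or $p$ is prime to the order of the fundamental group of $\GC^*$. So $p\nmid|A(s)|$, and $s$ lifts to some $\tilde s\in\tilde\GC^{*F}$ with $o(\tilde s)_p\le p$. Let $\tilde\theta\in\EC(\tilde\GC^F,\tilde s)$ lie over $\theta$, with Jordan decomposition $(\tilde s,\upsilon)$. If $\sigma$ acts on the $|\tilde\GC^F|$-th roots of unity as the $k$-th power, then $\tilde\theta^\sigma$ has Jordan decomposition $(\tilde s^k,\upsilon^\sigma)$; this is the theorem of Srinivasan and Vinroot \cite[Theorem 4.7.9]{GM}.

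A unipotent character of a simple factor has field of values $\Q$, $\Q_3$, $\Q_4$, $\Q_5$ or $\Q(\sqrt{\pm q_0})$, with $q_0$ a power of $r$. Only $\Q$ occurs in classical types, and only $\Q$ and $\Q_3$ occur outside types $F_4$, $E_7$ and $E_8$ \cite[\S4.5]{GM}. So $\tilde\theta$ is $\Gamma_1$-fixed. The number of constituents of $\tilde\theta_N$ divides $|A(s)|$. Hence $\Gamma_1$ fixes one of them, and therefore all of them.
\end{proof}

Write $N^*=\GC^{*F}$. The degree of $\theta$ is divisible by $|N^*:\CB_{N^*}(s)|_{r'}$, and the semisimple characters in $\EC(N,s')$ have degree $|N^*:\CB_{N^*}(s')|_{r'}$. Since $\theta$ has height zero, we obtain:
\begin{equation}\label{central}
\parbox{0.85\textwidth}{If all blocks in $\EC_p(N,s')$ have the same defect, then $t$ centralizes a Sylow $p$-subgroup of $\CB_{N^*}(s')$.}
\end{equation}

\begin{thm}\label{typeA}
Theorem \ref{qs} holds if $N=\mathrm{SL}_n(\eps q)$.
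\end{thm}

\begin{proof}
By Lemma \ref{small}, it suffices to show that $t^p=1$. Suppose not. Then $p\mid q-\eps$ by Lemma \ref{rigid}. Lift $s$ to $\tilde s=\tilde t\tilde s'\in\tilde N=\mathrm{GL}_n(\eps q)$. The set $\EC_p(\tilde N,\tilde s')$ is a single block \cite{FS,Br}, so the blocks in $\EC_p(N,s')$ are $\tilde N$-conjugate, and \eqref{central} applies.

Let $V$ be an eigenspace of $\tilde s'$ over $\overline{\mathbb F}_r$, and let $w$ be the restriction of $\tilde t$ to $V$. The group $\CB_{\tilde N}(\tilde s')$ acts on $V$ as some $\mathrm{GL}_l(\eps'q')$ with $p\mid q'-\eps'$. By \eqref{central}, $w$ lies in a Sylow $p$-subgroup $P$ of this group such that $[w,P]$ consists of scalars. By Lemma \ref{rigid}, $w^p$ is not a scalar, and $w$ has $p$ eigenspaces of equal dimension.

We use the description of $P$ by wreath products \cite{W,CF}. It is a direct product of groups $P_i$, acting absolutely irreducibly on summands $V_i$ of $V$. The dimensions of the $V_i$ are powers of $p$, each power occurring at most $p-1$ times. The group $P$ is generated by elements of order $p$, pseudo-reflections and, if $p=2$, elements with eigenvalues $i,-i,1,\dots,1$.

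If $[w,P]=1$, each eigenspace of $w$ is a sum of some of the $V_i$. By the uniqueness of $p$-adic expansions, $p$ of them cannot have equal dimension. So $[w,P_i]\ne1$ for some $i$. These commutators are scalars that act trivially on the other summands, so $V=V_i$. If $g$ is one of the generators above and $[w,g]=z$, then the set of eigenvalues of $g$ is stable under multiplication by $z$. It has fewer than $p^2$ elements, so $z^p=1$. Hence $w^p$ centralizes $P$ and is a scalar, a contradiction.
\end{proof}

\begin{thm}\label{other}
Theorem \ref{qs} holds if $N=\GC^F$ is not of type $A$.
\end{thm}

\begin{proof}
We have $o(s)\le6$. For odd $p$, this gives $t^p=1$, and Lemma \ref{small} applies. Let $p=2$. The Sylow $2$-subgroups of ${}^2G_2(q)$ have exponent $2$, so we may assume that $F$ is a Frobenius map. We use the same block classifications as \cite[\S7]{NRTV}.

(a) Suppose that $s'\ne1$. Then $o(s)\in\{3,5,6\}$, and $\CB^\circ_{\GC^*}(s)$ has no component of type $F_4$, $E_7$ or $E_8$. Lemma \ref{small}(ii) applies unless $o(s)=6$ and $\GC$ has type $E_7$. In that case the connected centralizers of $s'$ and $s$ have types $A_5A_2$ and $A_2^3T_1$, and $\EC_2(N,s')$ is a single block \cite[\S4]{KM}. The index of $\CB^\circ_{\GC^*}(s)^F$ in $\CB_{N^*}(s')$ is that of $\mathrm{GL}_3(\eps q)^2$ or $\mathrm{GL}_3(q^2)$ in $\mathrm{GL}_6(\eps q)$, so it is divisible by $4$. As $|A(s)|\le2$, this contradicts \eqref{central}.

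(b) Suppose that $s=t$ and that $\theta$ lies in the principal block. Then $\theta(1)$ is odd, and by \eqref{odd} we may assume that $\GC$ has type $E_6$. Now $\CB_{\GC^*}(s)$ is connected, and $s$ centralizes a Sylow $2$-subgroup of $N^*$. Suppose that $o(s)=4$. The symmetries of the alcove that come from the Weyl group $W$ form a group of order $3$, so the proof of Lemma \ref{rigid} shows that $B(s)\not\le W$. The automorphism group of the root system is $W\times\{\pm1\}$. Hence $s$ is conjugate to $s^{-1}$ in $\GC^*$, and then in $N^*$. This is impossible, because $\CB_{N^*}(s)$ has odd index. So $s^2=1$, and Lemma \ref{small}(ii) applies.

(c) It remains to consider non-principal unipotent $2$-blocks. There are none in classical types \cite[Theorem 21.14]{CE}. In exceptional types, by \cite{En} (see also \cite[Table 10]{KM2}), there are three possibilities: the block has central defect; $\GC$ has type $E_7$ and the corresponding block of $S$ has dihedral or Klein four defect groups; or $\GC$ has type $E_8$ and the block is one of two complex conjugate blocks attached to the cuspidal unipotent characters of $E_6(\pm q)$ with field $\Q_3$. In the first two cases, the height zero characters of the block of $S$ are $2$-rational \cite[Theorem 8.1]{Sa}, and Lemma \ref{centre} applies.

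In type $E_8$, either $s^2=1$, or $o(s)=4$ and $\CB_{\GC^*}(s)$ has type $D_5A_3$. By the facts recalled in part (b) of the proof of Lemma \ref{small}, $\Q(\theta)$ is $\Q_5$ or has degree at most $2$. The coefficients of the block idempotent generate a subfield of $\Q(\theta)$ of odd conductor. This subfield is not $\Q$, since the block is not real. Hence $\theta$ is $2$-rational.
\end{proof}

This completes the proof of Theorem \ref{qs}.

\section{Characters of Positive Height}

Throughout this section, $p$ and $G$ satisfy the hypotheses of Theorem D. These pass to sections and to central extensions of $G$.

\begin{lem}\label{five}
If $N$ is a component of $G$ and $\theta\in\Irr(N)$, then either $\theta$ is $\Gamma_1$-fixed, or $N$ is generic and $\theta$ is not rigid.
\end{lem}

\begin{proof}
If $N$ is not generic, use \cite[Theorem 6.1]{NT2} and, for the groups in part (b) of the proof of Theorem \ref{nongen}, the tables in \cite{Atlas}. If $\theta$ is rigid, then $t^p=1$ by Lemma \ref{rigid}, since $p^2\nmid\gcd(n,q-\eps)$ in type $A$. Now Lemma \ref{small}(i) applies.
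\end{proof}

\begin{thm}\label{pos}
Let $1\le k\le e$, and suppose that $\chi\in\Irr(G)$ is not $\Gamma_e$-fixed. Let $R$ be a $p$-subgroup with $|R|\ge p^{d(\chi)+k-1}$, let $x\in\CB_G(R)$ be $p$-regular, and let $J\nor R$ with $R^{p^e}\le J\le R^{p^k}$. Then $[(\chi_x)_J,1]\in p^k\OO$.
\end{thm}

\begin{proof}
We use induction on $|G:\ZB(\chi)|$, for all $k$ at once. The hypotheses and the conclusion pass to $G/\ker\chi$, so we may assume that $\chi$ is faithful. If $\chi$ is linear, then $R\in\Syl_p(G)$ and $\chi_J\ne1$, so the inner product is zero.

Suppose that $\chi$ descends to $\xi$. Then $\xi$ is not $\Gamma_e$-fixed. Expand $\chi_x$ by Lemma \ref{bimod}, and consider a term induced from a subgroup $S$ of index $p^i$. If $i\ge k$, it contributes a multiple of $p^k$ by Lemma \ref{power}. If $i<k$, then $S^{p^e}\le J\le S^{p^{k-i}}$ and $|S|\ge p^{d(\xi)+k-i-1}$. By induction, the term contributes a multiple of $p^i\cdot p^{k-i}$.

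So we may assume that $\chi$ is non-linear and does not descend. In particular it is primitive. We claim that some non-central $N\nor G$ has a $\Gamma_1$-fixed character $\theta$ under $\chi$. This is clear if $\OB_{p'}(G)$ is not central. If $\OB_p(G)$ is not central, its characteristic abelian subgroups are cyclic and central in $G$. By P.~Hall's theorem, $N=\Omega_1(\OB_p(G))$ is then extraspecial of exponent $p$, and we use this subgroup. Otherwise $G$ has a component, and the claim follows from Lemma \ref{five} and Theorem \ref{lus}.

Write $\chi=\tau\beta$ as in Lemma \ref{fact}, with $\tau$ fixed by $\Gamma_1$. Then $\beta$ is not $\Gamma_e$-fixed. Let $\hat R$ be the Sylow $p$-subgroup of the preimage of $R$ in $\hat G$. We replace $R$ by $\hat R$, $x$ by a $p$-regular preimage, and $J$ by the intersection of its preimage with $\hat R^{p^k}$. This changes neither the hypotheses nor the inner product.

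Since $p$ is odd, each irreducible character of $R$ is induced from a linear character $\lambda$ with the same field of values. The sum of the $\Gamma_1$-conjugates of $\lambda$ is induced from the restriction of $\lambda$ to $\ker(\lambda^p)$. So $\tau_x$ is an $\OO$-combination of characters $\alpha^R$, where $\alpha$ is a linear character of a subgroup and $\alpha^p=1$. Applying Lemma \ref{power} to the products $\alpha^R\beta_x$, we obtain
$$[(\chi_x)_J,1]\equiv\tau(x)\,[(\beta_x)_J,1]\pmod{p^k\OO}.$$

Let $i\ge0$ be minimal with $|R\cap N|\le p^{d(\theta)+i}$. The sum of the $N$-conjugates of $x$ acts in $\tau$ as the scalar $|N:\CB_N(x)|\tau(x)/\theta(1)$, which is therefore an algebraic integer. So $\tau(x)\in p^i\OO$, and we are done if $i\ge k$. If $i<k$, then $|RN/N|\ge p^{d(\beta)+k-i-1}$. By induction $[(\beta_x)_J,1]\in p^{k-i}\OO$, as required.
\end{proof}

\begin{proof}[Proof of Theorem D]
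Write $\chi(1)_p=p^h$. By Lemma \ref{count}, we may assume that $a\ge h+2$. Apply Theorem \ref{pos} with $e=a-1$, $k=h+1$, $R=P$, $x=1$ and $J=P^{p^e}$, and then use Lemma \ref{count} again.
\end{proof}

\end{document}
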